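\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\tsec}[1]{\medskip\noindent{\bf #1}.}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\title{Totally categorical structures, finite covers and algebraically closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

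\begin{abstract}
Every totally categorical theory is shown to be a reduct of the theory of a finite cover of a constructible set over an algebraically closed field. More generally, an $\aleph_0$-categorical structure is $\aleph_0$-stable if and only if it is interpretable in a finite cover of finitely many algebraically closed fields. Up to finite covers, the internal covers that occur in these structures are thus given by equations of the kind that define the Witt vectors. We also exhibit a totally categorical structure that is not interpretable in any finite cover of a module.
\end{abstract}

\maketitle

This paper starts from a difficulty recalled at the beginning of Hrushovski's \cite{H2}: totally categorical structures are built from internal covers, and one does not know what these covers look like. By work of Zilber \cite{Zi} and of Cherlin, Harrington and Lachlan \cite{CHL}, such a structure is reached from a pure set, or from a vector space $V$ over a finite field, in finitely many steps. A step attaches to each point already present either a finite set or an affine space. A single fiber is described by a definable groupoid \cite{H2}. The difficulty lies in the relations among different fibers. These are finitely generated \cite{AZ1}, \cite{H1}, and in special cases they have been computed by cohomological methods \cite{AZ2}. In the disintegrated case, where no affine spaces occur, there are structure theorems of Lachlan \cite{La} and Hrushovski \cite{H1}.

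We show that all the affine steps, however they are iterated and interleaved with finite ones, come from algebraic geometry. Any totally categorical theory has a model $M$ with a finite-to-one map to $K^m$, $K$ an algebraically closed field, such that $M$ induces no new structure on $K$ (Theorem~\ref{main}). The space $V$ becomes the additive group of $K$, definable sets go to constructible sets, and Morley rank becomes dimension. With several fields, one obtains a characterization of the $\aleph_0$-categorical, $\aleph_0$-stable structures (Theorem~\ref{several}).

Since these theories are one-based, and the standard example of an affine cover is $(\Zz/4\Zz)^{(\omega)}$, one might have expected modules to play this role. They cannot (Proposition~\ref{nomodule}). Nor can the finite covers be left out (Example~\ref{needed}). We do not classify the finite covers; for these see \cite{EMI} and \cite[\S4]{H2}.

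The proof looks for coordinates in which the relations between fibers are given by homogeneous polynomials of degree one, with fractional exponents. The prototype is the addition $(a,x)+(b,y)=(a+b,x+y+\sqrt{ab})$ of Witt vectors of length two in characteristic $2$. Finding such polynomials means solving an infinite linear system. Ramsey theory solves it over the finite field, once the structure has been suitably ordered. The solution is then spread over the finite extensions of that field, with bounded degree, and averaged over their multiplicative groups; only finitely many monomials survive. Finally, two orderings give coordinates that differ by an element of a finite group. The finite cover comes from this last step.

The averaging is modelled on the weight arguments of generic representation theory, cf.\ \cite{Ku}, \cite{FFSS}. Breen's vanishing theorem for the additive group on the perfect site \cite{Br} is in the same spirit. Our use of Ramsey theory follows the method of canonical functions \cite{BPT}.

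\section{Preliminaries}

We work with imaginaries throughout. Apart from the modules of \S\ref{examples}, structures have finitely many basic sorts and a countable language. Interpretations may use parameters, and are considered up to elementary equivalence. Models of $\aleph_0$-categorical, $\aleph_0$-stable theories are taken to be saturated; in the totally categorical case this is automatic. If $P$ is $0$-definable in such a model $M$, then by stable embeddedness every elementary permutation of $\acl(P)$, or of an invariant subset of it, extends to $M$, and types over $\acl(P)$ are orbits of $\Aut(M/\acl(P))$. Our general reference is \cite{Pi}.

\begin{defn}
Let $K$ be a structure whose sorts are among those of $\cK$. Then $\cK$ is a {\em finite cover} of $K$ if $K$ is stably embedded in $\cK$, acquires no new $0$-definable relations, and $\cK\subseteq\acl(K)$ in every elementary extension.
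\end{defn}

The group $\Aut(\cK/K)$ is then profinite. We do not ask it to be finite. The name is justified by:

\begin{lem}\label{fincov}
Let $\cK$ be a finite cover of $K$. Every imaginary $e$ of $\cK$ is algebraic over some $e'\in\dcl(e)\cap K^{eq}$. Hence every sort of $\cK^{eq}$ has a $0$-definable finite-to-one map into $K^{eq}$. If $K$ is stable, $\aleph_0$-stable, or stable and one-based, then so is $\cK$.
\end{lem}

\begin{proof}
Say $\phi(e,n)$ holds, with $n$ from $K$ and $\phi(x,n')$ algebraic for all $n'$. Let $e'\in K^{eq}$ code the set $\phi(e,K)$. Every conjugate of $e$ over $e'$ satisfies $\phi(x,n)$. The maps are obtained by compactness. For a tuple in the sorts of $K$, the type over $K$ determines the type over $\cK$, and this has finitely many extensions to a type of a point in the fiber above it. So types can be counted in $K$. One-basedness is unaffected by passing to interalgebraic tuples.
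\end{proof}

We will use the following results.

\begin{fact}[\cite{Zi}, \cite{CHL}]\label{zilber}
An $\aleph_0$-categorical, $\aleph_0$-stable theory is one-based and has finite Morley rank. Suppose it is totally categorical. Then after naming finitely many constants, one of the following holds.
\begin{enumerate}
\item The model is algebraic over an infinite $0$-definable set with no induced structure.
\item There is an infinite $0$-definable vector space $V$ over a finite field, with no further induced structure, and no nonalgebraic type is orthogonal to $V$.
\end{enumerate}
\end{fact}

In (2), constants in $V$ have been removed by dividing by the finite subspace $V\cap\acl(\emptyset)$.

\begin{fact}[\cite{HP}]\label{hp}
Let $G$ be a group definable over $C$ in a one-based stable theory. Then $G^0$ is abelian. Every stationary type in $G$ is generic in a coset of its stabilizer, which is connected and type-definable over $\acl(C)$.
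\end{fact}

\begin{fact}[\cite{AZ1}, \cite{H1}; see also \cite{CH}]\label{finlang}
In an $\aleph_0$-categorical, $\aleph_0$-stable structure, all relations are definable from finitely many of them. Every such structure is a reduct of a non-multidimensional one.
\end{fact}

A surjection $u:P\to Q$ of well-ordered sets is {\em rigid} if $a\mapsto\min u^{-1}(a)$ is increasing. The next statement is the Graham--Rothschild theorem \cite{GR} for $r=1$. The general case follows by the usual induction for product Ramsey theorems.

\begin{fact}\label{gr}
Given finite linear orders $P_l,Q_l$ $(l\le r)$ and a finite number of colours, there is $n$ with the following property. For any colouring of the tuples of rigid surjections $(f_l:[n]\to P_l)_{l\le r}$, there are rigid surjections $g_l:[n]\to Q_l$ such that all tuples $(u_l\circ g_l)_{l\le r}$, with $u_l:Q_l\to P_l$ rigid surjections, have the same colour.
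\end{fact}

By iteration, finitely many colourings, with different $P_l$ and the same $Q_l$, can be treated at once.

\section{Towers and frames}

Let $\F$ be a field with $q$ elements, and $\F_n$ its extension of degree $n$.

\begin{defn}
A {\em tower} is a totally categorical structure $M$ with disjoint $0$-definable sets $D_0,\dots,D_\nu$ such that, with $N_j=\acl(D_0\cup\dots\cup D_j)$:
\begin{enumerate}
\item $D_0=V$ is an $\F$-space as in Fact~\ref{zilber}(2);
\item for $j\ge1$ there are a $0$-definable surjection $\pi:D_j\to I_j\subseteq N_{j-1}$ and a $0$-definable action of $V$ on $D_j$, regular on each fiber of $\pi$;
\item $M\subseteq N_\nu$.
\end{enumerate}
The elements of $D_j$ are said to have {\em level} $j$.
\end{defn}

The finite steps of the usual coordinatization are absorbed here in the algebraic closures $N_j$. The next lemma is a form of Zilber's ladder theorem.

\begin{lem}\label{tower}
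In case (2) of Fact~\ref{zilber}, some finite cover of $M$ is a tower.
\end{lem}

\begin{proof}
Suppose $D_0,\dots,D_j$ have been found, and let $c\in M\setminus N_j$. By nonorthogonality there is $b\in\dcl(cN_j)\setminus N_j$ whose type over $N_j$ is $V$-internal. On the set $X$ of its realizations, $\Aut(M/N_j)$ induces a transitive definable group $G$. As $N_j$ is algebraically closed, $G$ is connected, hence abelian. So $G$ acts regularly, and its elements, being fixed by conjugation, lie in $N_j$.

A generic $g\in G$ is definable from a tuple $\bar v$ in $V$ over a model independent of $g$. Fact~\ref{hp}, applied to $(g,\bar v)$, shows that $G$ is isogenous to a power of $V$. Thus there is a definable surjective homomorphism $G\to V/U$ with $U$ a finite subspace. It is defined over $N_j$, by stable embeddedness. Dividing $X$ by its kernel gives a $V/U$-torsor $X_a$, defined over some $a\in N_j$, with a point in $\dcl(cN_j)\setminus N_j$.

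Let $I_{j+1}$ be the set of conjugates of $a$. For each $a'\in I_{j+1}$ adjoin a $V$-torsor with an equivariant map onto $X_{a'}$, and let $D_{j+1}$ be the union of these torsors. (This is the cover attached in \cite[\S3]{H2} to the groupoid of the action of $V$ on $\bigsqcup X_{a'}$.) It is a finite cover, unique up to isomorphism over $M$, and so it is totally categorical. The rank of $c$ over $N_{j+1}$ is smaller than over $N_j$. There are finitely many types of elements $c$ in the original structure, so the process ends.
\end{proof}

Until \S\ref{lifting} we fix the theory $T$ of a tower.

\tsec{Linear relations between fibers}
For $j\ge1$ let $E_j$ be the $\F$-space generated by $V$ and $D_j$, where the translate of $t\in D_j$ by $v\in V$ is identified with the sum $t+v$. There is an exact sequence
$$0\to V\to E_j\stackrel{\pi}{\to}\F[I_j]\to0 .$$
The elements of these spaces are imaginaries of $M$. Put
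$$E_j^0=E_j\cap N_{j-1},\qquad R_j=\pi(E_j^0).$$
By an {\em $N_j$-space} we mean an $\F$-space that is a union of $0$-definable subsets of $N_j$, with operations $0$-definable on these. Thus $V$, $E^0_{j+1}$, $R_{j+1}$ and $\F[I_{j+1}]$ are $N_j$-spaces. Such a space is {\em finitely generated} if it is spanned by the realizations of finitely many types.

\begin{lem}\label{elem}
Let $C\subseteq N_{j-1}$ be algebraically closed and $S\subseteq D_j$. Assume that $C$ contains $\pi(S)$ and $\mathrm{span}(S)\cap E_j^0$. Let $e$ be a map from $C\cup S$ to a model of $T$, elementary on $C$, taking $S$ into $D_j$ and commuting with $\pi$. Suppose
$$\sum\rho_i\,e(t_i)=e\Bigl(\sum\rho_it_i\Bigr)\quad\text{whenever }t_i\in S,\ \rho_i\in\F,\ \sum\rho_it_i\in E_j^0 .$$
Then $e$ is elementary.
\end{lem}

\begin{proof}
We may assume that $S$ is enumerated by a finite tuple $\bar t$, of length $k$, and that $e$ is the identity on $C$. Then $e(\bar t)=\bar t+\bar v$, where $\sum\rho_iv_i=0$ whenever $\sum\rho_it_i\in N_{j-1}$. The orbit of $\bar t$ under $\Aut(M/N_{j-1})$ is $\bar t+G$, for a definable subgroup $G$ of $V^k$. Since $N_{j-1}$ is algebraically closed, $G$ is connected. So it is defined by $\F$-linear equations. An equation $\sum\rho_ix_i=0$ holds on $G$ exactly when $\sum\rho_it_i$ is fixed by $\Aut(M/N_{j-1})$, i.e.\ lies in $N_{j-1}$. Hence $\bar v\in G$.
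\end{proof}

For $A\subseteq\bigcup D_i$ let $A_i$ be the set of elements of $A$ of level at most $i$.

\begin{defn}
A {\em $j$-frame} is a finite set $A\subseteq D_0\cup\dots\cup D_j$ such that for $1\le i\le j$, both $\pi(A\cap D_i)$ and $\mathrm{span}(A\cap D_i)\cap E_i^0$ are contained in $\acl(A_{i-1})$.
\end{defn}

\begin{lem}\label{frames}
Every finite set of elements of level at most $j$ lies in a $j$-frame. If $A$ is a frame then $\acl(A)\cap N_i=\acl(A_i)$. In particular $\acl(A)\cap V=\mathrm{span}(A_0)$.
\end{lem}

\begin{proof}
For the first statement, add elements so as to meet the conditions for $i=j,j-1,\dots,1$ in turn. By Lemma~\ref{elem}, an elementary permutation of $N_{i}$ over $\acl(A_{i})$ remains elementary when extended by the identity on $A\cap D_{i+1}$. Hence $\acl(A_{i+1})\cap N_{i}=\acl(A_{i})$.
\end{proof}

\begin{lem}\label{fg}
$R_j$ is finitely generated.
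\end{lem}

\begin{proof}
Add to $M$ the sort $I_j\times\F$, with its projection to $I_j$ and the translation action of $\F$. For each type of elements $\sum\rho_i[a_i]\in R_j$, add the relation $\sum\rho_ix_i=0$ on the corresponding tuples $(a_i,x_i)_i$. The resulting structure is interpretable in $M$, so by Fact~\ref{finlang} finitely many of the new relations suffice. Let $R\subseteq R_j$ be the space spanned by the corresponding types. The group of automorphisms over $M$ is the annihilator of $R_j$ in $\F^{I_j}$, and also that of $R$. So $R=R_j$.
\end{proof}

\section{Points and orderings}\label{orderings}

A {\em form} in the variables $X_t$ is an $\F$-linear combination of monomials $\prod X_t^{e_t}$ with $e_t\in\Zz[1/q]$, $e_t\ge0$ and $\sum e_t=1$. A form $P$ can be evaluated in any perfect field $k\supseteq\F$, and $P(\lambda x)=\lambda P(x)$. Substituting forms in a form gives a form. The letter $k$ will denote such a field.

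We seek equations, given by forms, for the relations of Lemma~\ref{elem}. They will depend on auxiliary orders, and we will need to compare two choices. This section and the next make up a single induction on $j$. At stage $j$ we define the {\em points} of level $j$, the {\em $j$-orderings} of a model, and the {\em admissible pairs} of $j$-orderings. A {\em $j$-system} is either a $j$-ordering or an admissible pair; every statement about systems is made once for each of the two kinds. A $j$-system includes a $(j-1)$-system, and a $(-1)$-system is empty. Stage $j$ ends with Proposition~\ref{polyext}, which allows stage $j+1$ to begin.

The points of level $j$ will form a set $Z_j(k)$ of functions $D_0\cup\dots\cup D_j\to k$. For a $j$-frame $A$ we write $Z_A(k)\subseteq k^A$ for the set of their restrictions to $A$. We will also define isomorphisms between $j$-frames taken from models with $j$-systems. In these terms:

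\begin{defn}
A {\em rule} on an $N_j$-space $E$ assigns, in every model with a $j$-system, a function $f(s)$ on $Z_j(k)^d$ to each $s\in E$. Here $k$, $d$ and the $\F$-space of values are fixed. We require that $f(s)$ be $\F$-linear in $s$, and that for every $j$-frame $A$ with $s\in\acl(A)$, the value $f(s)(\bar y)$ depend only on the isomorphism type of $(A,s,\bar y|A)$.

A {\em polynomial rule} gives functions $f(s):Z_j(k)\to k$ for all $k$, linearly in $s$. For $s\in\acl(A)$ they are required to be given by one form in the variables $(X_t)_{t\in A}$, depending only on the isomorphism type of $(A,s)$.
\end{defn}

\tsec{Points}
Let $Z_0(k)=\Hom_\F(V,k)$. Suppose $j\ge1$ and stage $j-1$ is complete. By Lemma~\ref{frames}, $v\mapsto(z\mapsto z(v))$ is a polynomial rule on $V$. By Proposition~\ref{polyext} for $(j-1)$-orderings, it extends to a polynomial rule $r_j$ on $E_j^0$, which we fix. Given a $(j-1)$-ordering $\omega$, a point of $Z_j(k)=Z_j^\omega(k)$ is a point $z\in Z_{j-1}(k)$ together with an $\F$-linear map $E_j\to k$, also written $z$, such that
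\begin{equation}\label{point}
z(s)=r_j^\omega(s)(z)\qquad(s\in E_j^0).
\end{equation}
Every point of level $j-1$ extends to one of level $j$. More precisely, for a $j$-frame $A$, the set $Z_A(k)$ consists of the $y\in k^A$ such that $y|A_{j-1}\in Z_{A_{j-1}}(k)$ and
$$\sum\rho_i\,y(t_i)=r_j\Bigl(\sum\rho_it_i\Bigr)(y|A_{j-1})\quad\text{whenever }t_i\in A\cap D_j,\ \sum\rho_it_i\in E_j^0 .$$
So $Z_A$ is the zero set of finitely many forms. The set $Z_j(k)$ contains $0$, and is stable under multiplication by $k^*$ and under $\Aut(k/\F)$.

\tsec{Comparison}
For an admissible pair $(\omega,\omega')$ of $(j-1)$-orderings we define a bijection $\theta:Z_j^\omega(k)\to Z_j^{\omega'}(k)$, given on each frame by forms. At level $0$ it is the identity. Given $\theta$ at level $j-1$, the formula
$$s\mapsto r_j^{\omega'}(s)\circ\theta-r_j^\omega(s)$$
defines a polynomial rule on $E_j^0$, vanishing on $V$. (For a pair, $Z$ always means $Z^\omega$.) By Lemma~\ref{fg} and Proposition~\ref{polyext} for pairs, it equals $\beta_j\circ\pi$ for some polynomial rule $\beta_j$ on $\F[I_j]$. Fix $\beta_j$ and put
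\begin{equation}\label{theta}
(\theta z)(t)=z(t)+\beta_j(\pi t)(z)\qquad(t\in E_j).
\end{equation}
The last term involves only the levels below $j$. So $\theta$ is a bijection onto $Z_j^{\omega'}(k)$, and it induces bijections $Z^\omega_A(k)\to Z^{\omega'}_A(k)$.

\tsec{Ordering the points}
A {\em $j$-preordering} is a $(j-1)$-ordering together with a linear order on each of the finite sets $Z_A(\F)$, $A$ a $j$-frame. The orders must be the given ones for $(j-1)$-frames, and all restriction maps $Z_B(\F)\to Z_A(\F)$, $A\subseteq B$, must be rigid. A {\em $j$-presystem} is either one $j$-preordering, or two whose $(j-1)$-orderings form an admissible pair. Let $r\in\{1,2\}$ be their number. Using $\theta$, we regard a presystem as giving $r$ orders on each $Z_A(\F)$.

A well-ordering of $Z_j(\F)$ induces orders on $Z_{j-1}(\F)$ and on each $Z_A(\F)$, by comparing least preimages. Well-orderings chosen level by level, each inducing the previous one, therefore give preorderings.

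An {\em isomorphism} between $j$-frames $A,A'$ in models with presystems is an elementary bijection $\acl(A)\to\acl(A')$ taking $A$ to $A'$, with two properties. First, it restricts to an isomorphism $A_{j-1}\to A'_{j-1}$ for the $(j-1)$-systems; it then identifies $Z_A$ with $Z_{A'}$, compatibly with $\theta$. Second, it preserves the $r$ orders on $Z_A(\F)$. Isomorphisms restrict to isomorphisms of subframes. An {\em embedding} is an isomorphism onto a frame of the target model.

The {\em pattern} of an enumerated frame is its isomorphism type. If points $y_1,\dots,y_d\in Z_A(\F)$ are included, we speak of a {\em marked pattern}. There are finitely many patterns of each size. This follows by induction, since each sort has finitely many types over $\acl(A_{j-1})$, and since the completion of a presystem to a system, below, does not split any pattern.

\begin{lem}\label{ramsey}
Fix $r$ and $d$. There is a model $U$ with a $j$-presystem and points $x_1,\dots,x_d\in Z_j(\F)$, with the following property. Let $B$ be a $j$-frame in any model with a $j$-presystem, and let $y_1,\dots,y_d\in Z_B(\F)$. Let the enumerated frames of $U$ of size at most $|B|$ be coloured with finitely many colours. Then there is an embedding $e:B\to U$ with $x_i\circ e=y_i$ for all $i$, such that for enumerated subframes $A\subseteq B$ the colour of $e(A)$ depends only on the marked pattern of $(A,\bar y|A)$.
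\end{lem}

\begin{proof}
Let $X$ be the disjoint union of $\{x_1,\dots,x_d\}$ and of $r$ copies $X_1,\dots,X_r$ of $\mathbb N$. Take $U\models T$ with $V(U)=\F^X$. Evaluation makes each $x\in X$ a point of level $0$. We proceed level by level. At level $i\le j$, extend each $x\in X$ to a point of $Z_i(\F)$, still called $x$. For $l\le r$, well-order $Z_i(\F)$ by putting $X_l$ first and sorting the other points according to their images in $Z_{i-1}(\F)$, arbitrarily within fibers. This induces the previous well-ordering, so we get an $i$-presystem. If $i<j$, complete it to an $i$-system, by Lemma~\ref{choice} at stage $i$. Observe that $t\mapsto(x(t))_{x\in X}$ maps each fiber of $\pi$ bijectively onto $\F^X$.

Let $(A,\bar y)$ be a marked frame. Let $f:X\to Z_A(\F)$ be a map with $f(x_i)=y_i$, such that $f|X_l$ is a rigid surjection for the $l$-th order.

\medskip\noindent{\bf Claim.} There is an embedding $e_f:A\to U$ with $x(e_f(t))=f(x)(t)$ for all $t\in A$, $x\in X$. Its restriction to $A$ is unique.
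\medskip

At level $0$ the formula defines a linear map on $\mathrm{span}(A_0)$. It is injective since $f$ is onto, and hence it is elementary. Suppose the embedding has been defined on $\acl(A_{i-1})$. For $t\in A\cap D_i$ we must take $e_f(t)$ to be the element over $e_f(\pi t)$ with the prescribed values $x(e_f(t))$. Let $s=\sum\rho_mt_m\in E_i^0$, with $t_m\in A\cap D_i$. Since $r_i$ is a rule, \eqref{point} gives, for each $x\in X$,
$$x(e_fs)=r_i(e_fs)(x)=r_i(s)(f(x))=\sum\rho_m\,f(x)(t_m)=x\Bigl(\sum\rho_m\,e_ft_m\Bigr).$$
The elements $e_fs$ and $\sum\rho_me_ft_m$ have the same image under $\pi$. Their difference is thus a vector killed by all $x$, and they are equal. By Lemma~\ref{elem}, $e_f$ is elementary on $\acl(A_{i-1})\cup A_i$.

At every level, $e_f$ preserves the $l$-th order on $Z_{A_i}(\F)$, because the initial segment $X_l$ already maps rigidly onto that set. So $A_i$ and its image have the same pattern. For $i<j$, the map therefore extends uniquely to an isomorphism for the $i$-systems. This proves the claim.

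By uniqueness, for $A\subseteq B$ and $g:X\to Z_B(\F)$ as above, $e_g$ agrees on $A$ with $e_{u\circ g}$, where $u:Z_B(\F)\to Z_A(\F)$ is the restriction map. This map is rigid for each of the $r$ orders.

For each marked pattern $(A,\bar y)$ occurring in $B$, a tuple of rigid surjections $f_l:[n]\to Z_A(\F)$ defines a map $f$ as above: send the rest of $X_l$ to the least element of the $l$-th order. This convention commutes with composition by rigid surjections. Colour the tuple by the colour of $e_f(A)$. Fact~\ref{gr} gives $g_l:[n]\to Z_B(\F)$, and $e=e_g$ is as required.
\end{proof}

\begin{cor}\label{canon}
Attach a profinite set of labels to each marked pattern. Consider a family of closed conditions, each relating the labels of subframes of a frame with a given marked pattern. Suppose the enumerated frames of $U$, marked by $\bar x$, can be labelled so that all the conditions hold. Then there is a labelling that depends only on the marked pattern and satisfies the conditions in every model with a presystem.
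\end{cor}

\begin{proof}
By compactness it suffices to meet finitely many clopen conditions. Embed the marked frames concerned in $U$, and let $B$ be a frame containing their images. Colour frames by the finite quotients of their labels on which the conditions depend, and apply Lemma~\ref{ramsey} to $(B,\bar x|B)$. Give each marked pattern the label of one of its occurrences in $e(B)$.
\end{proof}

\tsec{Ordering the algebraic closure}
An {\em order} on a subset of $M^{eq}$ will mean a linear order on each of its sorts.

\begin{lem}\label{choice}
For each pattern of a frame $A$ under a $j$-preordering one can select an isomorphism class of orders on $\acl(A)$, compatibly with passage to subframes. Call an order on $N_j$ {\em admissible} if it induces the selected class on every frame. For $r=2$ one can likewise select pairs of orders, each of which is the selected one for its own preordering. Moreover:
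\begin{enumerate}
\item Every $j$-presystem has an admissible order, or admissible pair of orders.
\item Two admissible orders for the same preordering are conjugate by an automorphism of $M$ fixing $N_{j-1}\cup D_j$ pointwise. (Here $N_{-1}=\emptyset$.)
\end{enumerate}
\end{lem}

\begin{proof}
Take $r=1$. The classes of orders for a given pattern form a profinite set. Any order on $N_j(U)$ gives a compatible labelling, so Corollary~\ref{canon} provides the selection. Statement (1) follows by compactness, as finitely many frames always lie in a single one. For $r=2$ argue in the same way, starting from one admissible order for each of the two preorderings of $U$.

For (2), the identity of each frame $A$ extends to an isomorphism between the two orders on $\acl(A)$. This is unique, since each sort of $\acl(A)$ is finite. It fixes $\acl(A_{j-1})$, since it preserves the order put there at stage $j-1$. The union of these maps is an elementary permutation of $N_j$, and extends to $M$.
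\end{proof}

A {\em $j$-system} is a $j$-presystem together with an admissible order, or admissible pair of orders. Isomorphisms of frames are now required to preserve these orders too. Two enumerated frames with the same pattern are then related by exactly one isomorphism. All these notions are invariant under isomorphisms of models.

\section{Solving linear equations by forms}

We continue stage $j$. Throughout this section $p:E'\to E$ is a $0$-definable linear map of $N_j$-spaces.

\begin{lem}\label{boolext}
Let $f$ be a rule on $E'$, with values in the functions $Z_j(\F)^d\to\F$, that vanishes on $\ker p$. Then $f=g\circ p$ for a rule $g$ on $E$.
\end{lem}

\begin{proof}
Complete the presystem of $U$ to a system. In $U$, choose a linear functional $\xi$ on $E$ with $\xi(ps)=f(s)(\bar x)$. Label a frame $A$ by the restriction of $\xi$ to $E\cap\acl(A)$. These labels are linear functionals, compatible with passage to subframes, and they take the value $f(s)(\bar x)$ at $ps$ for $s\in E'\cap\acl(A)$. As $f$ is a rule, the last condition depends only on the marked pattern. Corollary~\ref{canon} gives $g$.
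\end{proof}

\tsec{Finite extensions of $\F$}
A function on $Z_j(\F)^n$ has {\em width} at most $d$ if it is a sum of functions, each depending on at most $d$ of the $n$ arguments.

\begin{lem}\label{width}
Let $f$ be a rule on $E'$, with values in the functions $Z_j(\F)^n\to\F_n$ of width at most $d$, that vanishes on $\ker p$. Then $f=g\circ p$ for a rule $g$ on $E$ whose values also have width at most $d$.
\end{lem}

\begin{proof}
For $J\subseteq[n]$, let $\bar y_J$ be $\bar y$ with the entries outside $J$ replaced by the point $0$. Put
$$f_I(s)(\bar y)=\sum_{J\subseteq I}(-1)^{|I\setminus J|}f(s)(\bar y_J).$$
Each $f_I$ is a rule in the arguments indexed by $I$, and vanishes on $\ker p$. We have $f=\sum_If_I$, and $f_I=0$ for $|I|>d$. Apply Lemma~\ref{boolext} to each $\F$-component of the remaining $f_I$, and add.
\end{proof}

Fix a basis $b_1,\dots,b_n$ of $\F_n$ over $\F$. Both $Z_A(\F)^n$ and $Z_A(\F_n)$ are then subsets of $(\F^A)^n$. The {\em degree} of a function on either set is the least degree of a polynomial in these $n|A|$ coordinates that represents it. We note three elementary facts.
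\begin{enumerate}
\item[(i)] On $Z_A(\F)^n$, a function of degree at most $d$ has width at most $d$. A function of width at most $d$ has degree at most $d|A|(q-1)$.
\item[(ii)] On $Z_A(\F_n)$, the $\F_n$-valued functions of degree at most $D$ are the $\F_n$-linear combinations of products of at most $D$ factors $z(t)^{q^e}$. Indeed the maps $x\mapsto x^{q^e}$ span the $\F$-linear endomorphisms of $\F_n$.
\item[(iii)] In particular, a given form has degree bounded independently of $n$.
\end{enumerate}

\begin{lem}\label{phi}
For each $n$, and in every model with a $(j-1)$-ordering, there is a bijection $\Phi:Z_j(\F)^n\to Z_j(\F_n)$ with the following properties. It induces on each frame a bijection $Z_A(\F)^n\to Z_A(\F_n)$, depending only on the pattern of $A$. This bijection and its inverse have degree bounded in terms of $|A|$, independently of $n$.
\end{lem}

\begin{proof}
At level $0$ put $\Phi(\bar y)=\sum b_iy_i$. Given $\Phi$ at level $j-1$, consider the rule
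$$f(s)(\bar y)=r_j(s)(\Phi\bar y)-\sum b_i\,r_j(s)(y_i)\qquad(s\in E_j^0).$$
It vanishes on $V$. By Lemma~\ref{fg}, $E_j^0$ is spanned modulo $V$ by the realizations of finitely many types. These realizations are algebraic over frames of bounded size, and such frames have finitely many patterns. So by (i), (iii) and induction, the functions $f(s)$ have width bounded independently of $s$ and $n$. By Lemma~\ref{width} at stage $j-1$, $f=\gamma\circ\pi$ for a rule $\gamma$ on $\F[I_j]$ with the same bound. Put
$$\Phi(\bar y)(t)=\sum b_i\,y_i(t)+\gamma(\pi t)(\bar y)\qquad(t\in E_j).$$
This satisfies \eqref{point}. The term $\gamma(\pi t)(\bar y)$ involves only the lower levels. So the $y_i(t)$ are recovered from $z=\Phi(\bar y)$ as the components of $z(t)-\gamma(\pi t)(\Phi^{-1}z)$, and for any $z\in Z_j(\F_n)$ these components satisfy \eqref{point}. The bounds on degrees follow from (i).
\end{proof}

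\tsec{Averaging}
We can now complete the induction.

\begin{prop}\label{polyext}
Assume $p(E')$ is finitely generated. Let $f$ be a polynomial rule on $E'$ that vanishes on $\ker p$. Then $f=g\circ p$ for a polynomial rule $g$ on $E$.
\end{prop}

\begin{proof}
Fix $n\ge2$. As in the last proof, the functions $f(s)\circ\Phi$ have width bounded independently of $s$ and $n$. Apply Lemma~\ref{width} and compose with $\Phi^{-1}$. We obtain a rule $g_n$ on $E$, with values in the functions $Z_j(\F_n)\to\F_n$, such that $g_n\circ p=f$. For $s\in\acl(A)$, the function $g_n(s)$ on $Z_A(\F_n)$ has degree at most some $D$ depending only on $|A|$.

Replace $g_n(s)(z)$ by
$$-\sum_{\lambda\in\F_n^*}\lambda^{-1}g_n(s)(\lambda z).$$
This is again a rule. Since $f(s)$ is homogeneous of degree one, the equation $g_n\circ p=f$ persists. Expand $g_n(s)$ as in (ii). A product $\prod_{i\le m}z(t_i)^{q^{e_i}}$ is left unchanged by the averaging if
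\begin{equation}\label{weight}
\sum_{i\le m}q^{e_i}\equiv1\pmod{q^n-1},
\end{equation}
and is killed otherwise.

Suppose \eqref{weight} holds. The $e_i$ are residues modulo $n$. As long as $q$ of them have a common value $e$, replace those $q$ by the single residue $e+1$. This stops after fewer than $D$ steps. What remains is the base $q$ expansion of an integer in $[1,q^n-1]$ congruent to $1$, so it is the single residue $0$. Now undo the steps in $\Zz$, starting from the integer $0$. We find representatives $-D<e_i\le0$ with $\sum q^{e_i}=1$. Thus each surviving product is a monomial form, taken from a finite list that does not depend on $n$.

The coefficients still lie in $\F_n$. Choose $\eta\in\F_n$ of trace $1$ over $\F$, and replace $g_n(s)(z)$ by
$$\sum_{\sigma\in\mathrm{Gal}(\F_n/\F)}\sigma\bigl(\eta\,g_n(s)(\sigma^{-1}z)\bigr).$$
This too is a rule, and $g_n\circ p=f$ persists since $f$ has coefficients in $\F$. A coefficient $c$ has been replaced by the trace of $\eta c$. So for each isomorphism type $(A,s)$, the function $g_n(s)$ is now given by a form, from a finite set independent of $n$.

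Let $g$ assign to $(A,s)$ the limit of these forms along a nonprincipal ultrafilter on $\{m!:m\ge2\}$. We must check linearity, compatibility between a frame and a larger one, and $g\circ p=f$. Each instance says that a certain form vanishes on a certain $Z_B$. It does vanish on $Z_B(\F_{m!})$ for infinitely many $m$, hence on $Z_B(\F^{alg})$. By the Nullstellensatz it vanishes on $Z_B(k)$ for every $k$.
\end{proof}

\section{Lifting field automorphisms}\label{lifting}

Let $K\supseteq\F$ be algebraically closed, and let $M\models T$ have the same cardinality. Choose a $\nu$-ordering $\omega$ of $M$. Choose an $\F$-linear bijection $V\to K$ and extend it to a point $z\in Z^\omega_\nu(K)$. Then $z$ maps each fiber of $\pi$ bijectively onto $K$.

\begin{prop}\label{lift}
For each $h\in\Aut(K/\F)$ there is $\alpha\in\Aut(M)$ such that $(\omega,\alpha^*\omega)$ is an admissible pair and $z\circ\alpha=\theta(h\circ z)$.
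\end{prop}

\begin{proof}
Note that $hz\in Z^\omega_\nu(K)$. We arrange both statements level by level. At level $0$ let $\alpha$ be $z^{-1}hz$ on $V$.

Suppose they hold at level $j-1$. Then $\xi=\theta(hz)$ is defined at level $j$, and is a point of $Z_j^{\alpha^*\omega}(K)$ agreeing with $z\alpha$ on the lower levels. For $s\in E_j^0$, by \eqref{point} and transport of structure,
$$\xi(s)=r_j^{\alpha^*\omega}(s)(z\alpha)=r_j^\omega(\alpha s)(z)=z(\alpha s).$$
Keep $\alpha$ on $N_{j-1}$. For $t\in D_j$, redefine $\alpha t$ as the element over $\alpha(\pi t)$ with $z(\alpha t)=\xi(t)$. This is a permutation of $D_j$. If $s=\sum\rho_it_i\in E_j^0$, then $\sum\rho_i\alpha t_i$ and $\alpha s$ have the same images under $\pi$ and under $z$, so they are equal. By Lemma~\ref{elem}, $\alpha$ is elementary on $N_{j-1}\cup D_j$. Extend it to $M$.

At this point (also for $j=0$) the pair $(\omega,\alpha^*\omega)$ gives a $j$-presystem. It remains to adjust the two orders $\prec$ and $\alpha^*{\prec}$ on $N_j$. By Lemma~\ref{choice}(1) the presystem has an admissible pair of orders. By (2), after conjugating this pair, we may take it to be of the form $(\prec,\prec')$. By (2) again, $\prec'$ equals $\gamma^*\alpha^*{\prec}$ for some automorphism $\gamma$ fixing $N_{j-1}\cup D_j$ pointwise. Replace $\alpha$ by $\alpha\gamma$.
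\end{proof}

\begin{thm}\label{main}
Every totally categorical theory has a model $M$ admitting a finite-to-one map $c:M\to K^m$, with $K$ an algebraically closed field, such that the structure $(M,K,c)$ is a finite cover of $K$ with finitely many constants. In the non-disintegrated case, $K$ contains the finite field $\F$ of the theory, and the constants are the elements of $\F$.
\end{thm}

\begin{proof}
By Lemma~\ref{fincov} and elimination of imaginaries in $K$, it is enough to interpret $M$ in a finite cover of $K$. In case (1) of Fact~\ref{zilber}, simply put a field structure on the pure set. In case (2), by Lemma~\ref{tower}, we may assume that $M$ is a tower.

Take $K,\omega,z$ as above. The conditions defining an ordering and a point are first order, in a language with predicates for the orders and for the finitely many patterns of each size. So we may assume that $(M,K,\omega,z)$ is $\aleph_1$-saturated.

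Choose a frame whose algebraic closure realizes every $1$-type of the basic sorts of $M$. Enumerate it, say with length $m$, and let $Y$ be the set of tuples of the same type. Then $M\subseteq\acl(Y)$. The map $Y\to K^m$, $A\mapsto z(A)$, is finite-to-one. Indeed $z(A)$ determines $A_0$; given $A_{j-1}$, there are finitely many possibilities for $\pi(t)$, $t\in A\cap D_j$; and $t$ is determined by $\pi(t)$ and $z(t)$.

Let $h$ and $\alpha$ be as in Proposition~\ref{lift}, and $A\in Y$. By \eqref{theta},
$$z(\alpha A)=u(h\,z(A)),$$
where $u:K^m\to K^m$ adds to each variable a form in the variables of lower level. The map $u$ depends only on the pattern of $A$ for the pair $(\omega,\alpha^*\omega)$. Hence only finitely many maps $u$ occur, as $A$ and $h$ vary. The group of all triangular substitutions of this shape is solvable and of finite exponent. So these $u$ generate a finite group $\Gamma$ of $\F$-definable permutations of $K^m$.

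Let $c_0(A)$ be the code in $K$ of the orbit $\Gamma z(A)$. Then $c_0$ is finite-to-one on $Y$, and $c_0(\alpha A)=h\,c_0(A)$. Put $\cK=(M,K,c_0)$. We have shown that $\cK\subseteq\acl(K)$, and that every element of $\Aut(K/\F)$ extends to an automorphism of $\cK$.

Let $X\subseteq K^n$ be definable in $\cK$. Its parameters are algebraic over a countable algebraically closed subfield $k_0\supseteq\F$. So $X$ has a finite orbit under $\Aut(K/k_0)$, and there is $N\ge1$ such that $h^N$ preserves $X$ for every $h$ in this group. Two independent realizations of a field type over $k_0$ can be taken as the terms $x_0,x_N$ of a Morley sequence $x_0,\dots,x_N$, which some $h$ permutes cyclically. So both lie in $X$ or neither does. It follows that $X$ is a union of field types over $k_0$. By saturation, $X$ is constructible. If $X$ is $0$-definable, it is invariant under $\Aut(K/\F)$, and hence defined over $\F$. By saturation again, these properties pass to all models of the theory of $\cK$. So $\cK$ is a finite cover of $K$.
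\end{proof}

\begin{remark}
The map $c$ takes Morley rank in $M$ to dimension. Indeed $V$, or the pure set, has dimension $1$ in $\cK$. So does every strongly minimal set of $M^{eq}$, being in finite-to-finite correspondence with it. Both rank and dimension are additive along a coordinatization by such sets.
\end{remark}

\tsec{Several geometries}
The argument applies with little change when there is more than one dimension.

\begin{thm}\label{several}
An $\aleph_0$-categorical structure is $\aleph_0$-stable if and only if it is interpretable in a finite cover of a disjoint union of finitely many algebraically closed fields.
\end{thm}

\begin{proof}
One direction is Lemma~\ref{fincov}. For the other, by Fact~\ref{finlang} we may assume the structure is non-multidimensional. After naming constants, every nonalgebraic type is nonorthogonal to one of finitely many pairwise orthogonal $0$-definable sets, each a pure set or a pure vector space. Expand the pure sets to vector spaces. We now have spaces $V^\kappa$ over finite fields $\F^\kappa$, on which $\Aut(M)$ induces $\prod_\kappa GL(V^\kappa)$.

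In the definition of a tower, let $D_0$ be the union of the $V^\kappa$, and let each $D_j$ be a family of torsors under one of them. The space $E_j$ is formed over the corresponding field. The proofs of \S2 are unchanged, with total categoricity replaced by $\aleph_0$-categoricity and $\aleph_0$-stability.

Points, forms, $\theta$ and $\Phi$ are defined for each $\kappa$ separately, using only $V^\kappa$ and the $D_j$ attached to it. A preordering orders $Z^\kappa_A(\F^\kappa)$ for every $\kappa$. Thus a form involves the variables of one $\kappa$ only, though the pattern on which it depends involves all of them. In Lemma~\ref{ramsey}, take one set $X^\kappa$ for each $\kappa$, a saturated $U$ with $V^\kappa(U)=(\F^\kappa)^{X^\kappa}$, and a map $f^\kappa$ on each $X^\kappa$. The claim there uses at each level only the corresponding $f^\kappa$, and Fact~\ref{gr} is applied with one factor for each pair $(\kappa,l)$. In \S4 one treats a single $\kappa$ at a time.

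Finally take an algebraically closed field $K^\kappa\supseteq\F^\kappa$ for each $\kappa$, all of the same cardinality, so that $M$ is saturated. The proofs of Proposition~\ref{lift} and Theorem~\ref{main} apply to $h\in\prod_\kappa\Aut(K^\kappa/\F^\kappa)$.
\end{proof}

\tsec{Groupoids}
In the language of \cite{H2}, the theorem gives a rank-preserving expansion in which every definable groupoid with a single isomorphism class reduces to one with finitely many objects.

\begin{cor}
In the structure $(M,K,c)$, every nonempty set definable over a set $C$ of imaginaries has a point in $\acl(C)$. Hence every $C$-definable groupoid with a single isomorphism class has a $C$-definable full subgroupoid with a finite, nonempty set of objects.
\end{cor}

\begin{proof}
By Lemma~\ref{fincov}, the set maps with finite fibers onto a constructible set. The latter has a point algebraic over its code.
\end{proof}

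\section{Examples}\label{examples}

\tsec{Modules do not suffice}
Let $V$ be a countably infinite vector space over the field with two elements. Let $\mu:V\times V\to V$ be symmetric and bilinear, with $\mu(a,a)=a$. Put $D=V^3$, and write $D(a,b)$ for the fiber over the first two coordinates. Let $M_\mu$ have the sorts $V$ and $D$, with the addition of $V$, the projection $D\to V^2$, the action of $V$ on the third coordinate, and the operations
\begin{align*}
(a,b,x)+_1(a',b,x')&=(a+a',b,x+x'),\\
(a,b,x)+_2(a,b',x')&=(a,b+b',x+x'),\\
\tau(a,b,x)&=(b,a,x+\mu(a,b)).
\end{align*}
Two choices of $\mu$ differ by an alternating map. This can be written $\phi(a,b)+\phi(b,a)$ with $\phi$ bilinear, and then $x\mapsto x+\phi(a,b)$ is an isomorphism between the two structures.

Taking $V$ to be the countable atomless Boolean ring and $\mu(a,b)=ab$, we see that $M_\mu$ is $\aleph_0$-categorical. Taking $V$ to be an algebraically closed field of characteristic $2$ and $\mu(a,b)=\sqrt{ab}$, we see that it is $\aleph_0$-stable, with $V$ strongly minimal. The fibers $D(a,b)$ are in definable bijection with $V$, so there are no Vaughtian pairs. Thus $M_\mu$ is totally categorical.

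The set $W=\bigcup_aD(a,a)$ is a definable abelian group. The sum of $t\in D(a,a)$ and $t'\in D(b,b)$ is $(t+_2u)+_1(\tau u+_2t')$, for any $u\in D(a,b)$. In coordinates, $(a,x)+(b,y)=(a+b,x+y+\mu(a,b))$. In particular $2(a,x)=(0,a)$.

\begin{prop}\label{nomodule}
$M_\mu$ is not interpretable in a finite cover of any module.
\end{prop}

\begin{proof}
Suppose it is interpreted in such a cover $\cN$. Work in a universal domain, over a sufficiently saturated small model $C$. By Lemma~\ref{fincov}, $\cN$ is stable and one-based. Every imaginary of a module is interalgebraic with a coset of a positive primitive subgroup, so every imaginary of $\cN$ is interalgebraic with an element of a $0$-definable abelian group.

Let $a,b$ be independent generics over $C$ of the connected component $V^0$, computed in $\cN$. We first show that $D(a,b)\subseteq\acl(C\cup V)$.

Take $t\in D(a,b)$, and group elements $\tilde a,\tilde b,\tilde t$ interalgebraic with $a,b,t$ respectively; say $\tilde t\in G$. By Fact~\ref{hp}, $(\tilde a,\tilde b,\tilde t)$ is generic over $C$ in a coset of a connected group $H$. Let $H_0=\{y:(0,0,y)\in H\}$. Likewise $\stp(t,\tilde t/Cab)$ is generic in an orbit of a connected subgroup $J\le V\times G$, defined over $C$. As $t$ and $\tilde t$ are interalgebraic, both projections of $J$ have finite kernel. The image of $J$ in $G$ is the stabilizer of $\stp(\tilde t/Cab)$, namely $H_0^0$. Every coset of $H_0^0$ in $H_0$ meets $C$. Hence $H_0\subseteq\acl(C\cup V)$.

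Take independent copies $(a_i,\tilde a_i)$ of $(a,\tilde a)$ and $(b_j,\tilde b_j)$ of $(b,\tilde b)$, for $i,j\in\{1,2\}$. Complete each of the four combinations by $(t_{ij},\tilde t_{ij})$ to a copy of the whole tuple over $C$. Then
$$\tilde t_{11}-\tilde t_{12}-\tilde t_{21}+\tilde t_{22}\in H_0 .$$
Let $\gamma$ be an automorphism over $\acl(C\cup V)$. It fixes this element, and $(\gamma t_{ij}-t_{ij},\,\gamma\tilde t_{ij}-\tilde t_{ij})\in J$ for all $i,j$. Taking the alternating sum gives $(\gamma u-u,0)\in J$, where
$$u=(t_{11}+_2t_{12})+_1(t_{21}+_2t_{22})\in D(a_1+a_2,b_1+b_2).$$
So $u$ has finitely many conjugates over $\acl(C\cup V)$, and belongs to that set. Since $(a_1+a_2,b_1+b_2)$ has the same type over $C$ as $(a,b)$, our assertion follows.

It applies also to the pair $(a,a+b)$. Using $+_2$, we get $D(a,a)\subseteq\acl(C\cup V)$. We conclude as in the study of groups interpretable in modules \cite{EPP}. Let $w\in D(a,a)$ be algebraic over $C\bar v$, with $\bar v\in V^k$. Then $(w,\bar v)$ is generic over $C$ in a coset of a group $J'\le W\times V^k$, and $J'\cap(W\times0)$ is finite. Let $(w',\bar v')$ be an independent copy, with $w'\in D(a',a')$. Doubling the difference of the two tuples shows that $(0,a+a')\in W$ lies in this finite group. But $a+a'$ is generic in $V^0$ over $C$, a contradiction.
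\end{proof}

\tsec{Finite covers are needed}
The obstruction here is a failure of commutation, as for the non-algebraic Zariski geometries of \cite{HZ}.

\begin{example}\label{needed}
Let $S$ be a pure set and $\ell\in\{2,3\}$. An ordered pair of disjoint, cyclically ordered $\ell$-element subsets of $S$ determines a torsor under $Q=(\Zz/\ell\Zz)^2$, namely their product. Let $G_\ell\to Q$ be a nonabelian central extension of order $\ell^3$. Cover each of these torsors freely by a $G_\ell$-torsor. Doing this for both values of $\ell$ gives a totally categorical structure. It is not interpretable in an algebraically closed field.

For suppose it is, over an algebraically closed subfield $k$, and choose $\ell\neq\mathrm{char}(k)$. Let $Y$ be a component of $S$ of positive dimension. A generic point of $Y^{2\ell}$ gives a pair of cycles, and $Q$ acts on $L=k(Y^{2\ell})$ by rotating them. The absolute Galois group of $L^Q$ acts on the fiber over this pair, so its map to $Q$ lifts to $G_\ell$.

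Now $Q$ fixes a smooth point on the diagonal of $Y^{2\ell}$. Choose local parameters there that are eigenvectors for $Q$. This embeds $L$ equivariantly in an iterated Laurent series field $\hat L$ over $k$. The field $\hat L^Q$ is henselian with residue field $k$, so its Galois $\ell$-extensions are abelian. Hence an abelian subgroup of $G_\ell$ maps onto $Q$, which is impossible.
\end{example}

Pseudo-finite fields can define choices that algebraically closed fields cannot, and they interpret the classical forms as well as vector spaces.

\begin{problem}
Is every totally categorical structure interpretable in a pseudo-finite field? Is every smoothly approximable structure \cite{CH} interpretable in a finite cover of finitely many pseudo-finite fields?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AZ1} G. Ahlbrandt, M. Ziegler, Quasi-finitely axiomatizable totally categorical theories, Ann. Pure Appl. Logic 30 (1986), 63--82.

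\bibitem{AZ2} G. Ahlbrandt, M. Ziegler, What's so special about $(\Zz/4\Zz)^\omega$?, Arch. Math. Logic 31 (1991), 115--132.

\bibitem{BPT} M. Bodirsky, M. Pinsker, T. Tsankov, Decidability of definability, J. Symbolic Logic 78 (2013), 1036--1054.

\bibitem{Br} L. Breen, Extensions du groupe additif sur le site parfait, in {\em Surfaces alg\'ebriques}, Lecture Notes in Math. 868, Springer, 1981.

\bibitem{CHL} G. Cherlin, L. Harrington, A. H. Lachlan, $\aleph_0$-categorical, $\aleph_0$-stable structures, Ann. Pure Appl. Logic 28 (1985), 103--135.

\bibitem{CH} G. Cherlin, E. Hrushovski, {\em Finite structures with few types}, Ann. of Math. Studies 152, Princeton University Press, 2003.

\bibitem{EMI} D. M. Evans, D. Macpherson, A. A. Ivanov, Finite covers, in {\em Model theory of groups and automorphism groups}, London Math. Soc. Lecture Note Ser. 244, Cambridge University Press, 1997, 1--72.

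\bibitem{EPP} D. M. Evans, A. Pillay, B. Poizat, A group in a group, Algebra and Logic 29 (1990).

\bibitem{FFSS} V. Franjou, E. M. Friedlander, A. Scorichenko, A. Suslin, General linear and functor cohomology over finite fields, Ann. of Math. 150 (1999), 663--728.

\bibitem{GR} R. L. Graham, B. L. Rothschild, Ramsey's theorem for $n$-parameter sets, Trans. Amer. Math. Soc. 159 (1971), 257--292.

\bibitem{H1} E. Hrushovski, Totally categorical structures, Trans. Amer. Math. Soc. 313 (1989), 131--159.

\bibitem{H2} E. Hrushovski, Groupoids, imaginaries and internal covers, Turkish J. Math. 36 (2012), 173--198. Section numbers refer to the arXiv version.

\bibitem{HP} E. Hrushovski, A. Pillay, Weakly normal groups, in {\em Logic Colloquium '85}, North-Holland, 1987, 233--244.

\bibitem{HZ} E. Hrushovski, B. Zilber, Zariski geometries, J. Amer. Math. Soc. 9 (1996), 1--56.

\bibitem{Ku} N. J. Kuhn, Generic representations of the finite general linear groups and the Steenrod algebra I, Amer. J. Math. 116 (1994), 327--360.

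\bibitem{La} A. H. Lachlan, Structures coordinatized by indiscernible sets, Ann. Pure Appl. Logic 34 (1987), 245--273.

\bibitem{Pi} A. Pillay, {\em Geometric stability theory}, Oxford Logic Guides 32, Oxford University Press, 1996.

\bibitem{Zi} B. Zilber, {\em Uncountably categorical theories}, Transl. Math. Monographs 117, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
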